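\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz-cd}
\usepackage{enumitem}
\usepackage[colorlinks=true,linktocpage=true,linkcolor=blue,citecolor=red]{hyperref}
\setenumerate[1]{label=(\arabic*)}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Wcal}{\mathcal{W}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\Gpd}{\mathrm{Gpd}}
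\newcommand{\op}{\mathrm{op}}
\newcommand{\sk}{\mathrm{sk}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}

\title{Quillen model structures for Grothendieck\\ $\infty$-groupoids and $n$-groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for every coherator, Grothendieck's $\infty$-groupoids form a proper combinatorial Quillen model category, which is Quillen equivalent to topological spaces. No bound is imposed on the dimension of the arities of the operations, so the original definition is covered. We also prove that, for every $n$, Grothendieck $n$-groupoids form a proper Quillen model category which presents the homotopy $n$-types. Previous work gave left semi-model structures, for $n \leqslant 3$ and, very recently, for $n=\infty$ in the convention of Ara and Henry. Our proof does not rely on these results. We look for a homotopy type that is defined by a single formula on all objects, cofibrant or not. We show that the category of elements is such a homotopy type: it has the correct homotopy groups, and it turns all cell attachments into homotopy pushouts. As an application, every coherator is a strict test category.
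\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{Hen20}, S.~Henry separates the construction of a Quillen model structure into two problems. The first concerns only the \emph{core}, that is, the cofibrations between cofibrant objects and the fibrations between fibrant objects. Its solution is a weak model structure. The second concerns all the other objects and maps. A general object has two candidate homotopy types, read on a cofibrant and on a fibrant replacement. Under suitable hypotheses, one has a Quillen model category exactly when they agree \cite[Proposition 5.3]{Hen20}. Our method for the second problem resembles this criterion: find one functor to spaces, defined uniformly on all objects, which inverts both the anodyne fibrations and the anodyne cofibrations.

The present paper applies this method to the weak globular $\infty$-groupoids of A.~Grothendieck \cite{Gro83}, in the form given by G.~Maltsiniotis \cite{Mal10}. These are the models of certain algebraic theories called coherators. The \emph{homotopy hypothesis} asserts that they present all homotopy types. Its truncated, or generalized, form asserts that $n$-groupoids present the $n$-types.

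Their homotopy groups and weak equivalences were studied by D.~Ara \cite{Ara13}. Henry \cite{Hen16} reduced the homotopy hypothesis to a \emph{pushout conjecture}: for a cellular $\infty$-groupoid $X$, the map $X \to X \amalg_{D_k} D_{k+1}$ is a weak equivalence. The case of $3$-groupoids was settled by E.~Lanari and Henry \cite{Lan18,HL23}, and J.~Taylor \cite{Tay26} has proposed a strategy for general $n$. In September 2026, the preprint \cite{OAI26} proved the pushout conjecture for cellular $\infty$-groupoids, and the homotopy hypothesis, for coherators in the convention of Ara and Henry. The restriction to cellular objects is a restriction to the core, and it leads to a left semi-model structure. A Quillen model structure requires the same statement for an arbitrary $X$, in which composites may satisfy any strict equations.

\bigskip

We prove the following results:

\begin{itemize}
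\item For every coherator, $\infty$-groupoids form a proper combinatorial Quillen model category, and the fundamental $\infty$-groupoid functor is a right Quillen equivalence (Theorem~\ref{th:main}). In particular, the pushout conjecture holds for all $X$. This covers the original coherators of \cite{Mal10}, as well as those of \cite{Ara13}, where the dimension of the arities is bounded.

\item For every finite $n$, Grothendieck $n$-groupoids form a proper combinatorial Quillen model category, and the generalized homotopy hypothesis holds (Theorem~\ref{th:truncated}). Here we do keep Ara's bound on the arities; we do not treat $n$-groupoids without it.

\item For every contractible globular theory, the category of elements of a model $X$ has the same homotopy groups as $X$ (Theorem~\ref{th:nerve}). It follows that every coherator is a strict test category (Corollary~\ref{cor:test}). The analogous statement for the theory of strict $\infty$-groupoids is due to Ara \cite{Ara12}.

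\item For every cellular globular theory, the category of elements sends cell attachments to homotopy pushouts, with no cofibrancy assumption (Theorem~\ref{th:cells}).

\item Appendix~\ref{sec:bounded} contains the elementary facts on bounded theories that are needed to compare the conventions and to truncate.
\end{itemize}

The last two theorems are the two halves of the method described above. The first uses only that a coherator is contractible, and the second only that it is cellular. We never construct a path object by explicit formulas. For the coherators considered in \cite{OAI26}, the equivalence between the homotopy theories of $\infty$-groupoids and of spaces is due to that preprint, and we recover it along the way. To our knowledge, the Quillen model structures, the treatment of arbitrary coherators, the case of all finite $n \geqslant 4$ and the test category theorem are new.

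\bigskip

Several ingredients have precedents. Presheaves on a globular theory were used to attach a space to a weak $\infty$-groupoid by C.~Berger \cite{Ber02} and D.-C.~Cisinski \cite{Cis07}, for Batanin's definition. Cisinski showed that a space can be recovered from its fundamental $\infty$-groupoid, a result of which Lemma~\ref{lem:counit} is an analogue. The induction on hom-objects in Section~\ref{sec:nerve} is in the tradition of Segal's delooping and of Z.~Tamsamani's work \cite{Tam99}. The description of pushouts in Lemma~\ref{lem:pushout} follows T.~Nikolaus \cite{Nik11} and J.~Bourke \cite{Bou20}. The cancellation of cells in Proposition~\ref{prop:B} resembles K.~Brown's collapsing schemes \cite{Bro92}.

Unlike part of \cite{Hen20}, our arguments are not constructive: Section~\ref{sec:cells} depends on deciding whether a diagram lies in a given subobject.

\section{Preliminaries and terminology}
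\label{sec:prelim}

This section recalls the definition of $\infty$-groupoids, and then extracts from \cite{Hen20} the recognition principle that we will use.

We write $\Top$ for the category of compactly generated spaces and $\Scal$ for the $\infty$-category of spaces. A map of spaces is \emph{$m$-connected} if its homotopy fibres are $(m-1)$-connected. Every map is $(-1)$-connected, and a space is $(-1)$-connected if it is nonempty. For $m \geqslant 0$, a map is $m$-connected if and only if it is surjective on $\pi_0$ and induces an $(m-1)$-connected map on the space of paths between any two points. Homotopy colimits preserve $m$-connected maps.

\begin{notation}
We denote by $D_k$ the globular set generated by a $k$-cell and by $\partial D_k$ its boundary, with $\partial D_0 = \emptyset$. A \emph{sphere} in a globular set $G$ is a map $\partial D_k \to G$; for $k \geqslant 1$ it is a pair of parallel $(k-1)$-cells. A globular set is \emph{contractible} if every sphere, for every $k \geqslant 0$, is the boundary of a $k$-cell. The geometric realization $|G|$ is a CW complex with one $k$-cell for each $k$-cell of $G$.

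The suspension $\Sigma G$ has two $0$-cells, $0$ and $1$, and its $(k+1)$-cells are the $k$-cells of $G$. The \emph{globular sums} form the smallest class of globular sets which contains $D_0$ and which, together with $A_1,\dots,A_k$, contains the object
\[ \Sigma A_1 \vee \dots \vee \Sigma A_k \]
obtained by gluing the suspensions end to end. They span a full subcategory $\Theta_0$ of globular sets, and their realizations are contractible. The letter $A$ always denotes a globular sum.
\end{notation}

\begin{definition}
Let $\Theta_0 \to \Dcal$ be a functor which is the identity on objects.
\begin{itemize}
\item A \emph{model} of $\Dcal$ is a presheaf $X$ on $\Dcal$ whose restriction to $\Theta_0$ is of the form $A \mapsto \Hom(A,G)$ for a globular set $G$. We also write $X$ for $G$.
\item $\Dcal$ is a \emph{globular theory} if the representable presheaves are models.
\item A globular theory is \emph{contractible} if the representable models are contractible globular sets.
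\end{itemize}
\end{definition}

The category $\Mod(\Dcal)$ of models is locally finitely presentable. Its limits and filtered colimits are computed in globular sets, or equivalently in presheaves. The forgetful functor to globular sets has a left adjoint $F$, and $FA$ is the presheaf represented by $A$. Thus an element of $X(A)$ is both a map of globular sets $A \to X$ and a morphism of models $FA \to X$. The initial model is empty.

\begin{definition}\label{def:coherator}
A \emph{generator} over a globular theory $\Dcal$ is a triple $\varphi=(k,A,b)$, where $k \geqslant 1$ and $b \colon \partial D_k \to FA$ is a sphere. We call $k$ its \emph{dimension} and $A$ its \emph{arity}. The theory $\Dcal[\varphi]$ is obtained by freely adding a filler for $b$. Its models are the $\Dcal$-models $X$ equipped, for each $x \in X(A)$, with a $k$-cell $\varphi(x)$ whose boundary is $x \circ b$.
\begin{itemize}
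\item A theory $\Ccal$ is \emph{cellular} if it is the last term of a continuous well-ordered sequence $(\Ccal_\alpha)_{\alpha \leqslant \lambda}$ with $\Ccal_0 = \Theta_0$ and $\Ccal_{\alpha+1} = \Ccal_\alpha[\varphi_\alpha]$. At a limit stage, a model is a globular set equipped with all the previous operations.
\item A cellular theory is \emph{bounded} if all its generators satisfy $\dim A \leqslant k$.
\item A \emph{coherator} is a cellular contractible theory. Its models are called \emph{$\infty$-groupoids}.
\end{itemize}
\end{definition}

\begin{remark}
In \cite{Mal10} the generators are added in countably many batches. Well-ordering each batch gives the form above. The coherators of \cite{Ara13} are bounded, and fillers are only required for the spheres $\partial D_k \to FA$ with $\dim A \leqslant k$. By Corollary~\ref{cor:bounded}, they are coherators in our sense.
\end{remark}

\begin{definition}\label{def:we}
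Let $f \colon X \to Y$ be a morphism of models of a contractible theory.
\begin{itemize}
\item $f$ is \emph{$m$-connected} if the following holds for all $k \leqslant m$. Given a sphere $\sigma \colon \partial D_k \to X$ and a $k$-cell $w$ of $Y$ with boundary $f\sigma$, there are a $k$-cell $w'$ of $X$ with boundary $\sigma$ and a $(k+1)$-cell from $f(w')$ to $w$.
\item $f$ is a \emph{weak equivalence} if it is $m$-connected for all $m$.
\item $X$ is an \emph{$n$-type} if every sphere $\partial D_k \to X$ with $k \geqslant n+2$ bounds a cell.
\end{itemize}
\end{definition}

These weak equivalences are the usual ones, defined by homotopy groups \cite[Theorem 4.18]{Ara13}.

\begin{definition}[\cite{Hen20}]
A \emph{premodel category} is a complete and cocomplete category with two weak factorization systems, (cofibrations, anodyne fibrations) and (anodyne cofibrations, fibrations), in which anodyne cofibrations are cofibrations. A \emph{core fibration} is a fibration with fibrant target. A cofibration is \emph{acyclic} if it has the left lifting property against the core fibrations. The premodel category is \emph{left saturated} if all its acyclic cofibrations are anodyne.
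\end{definition}

A premodel category in which every object is fibrant is left saturated. We will use two further facts.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} For every acyclic cofibration $i$, there is an anodyne cofibration $j$ such that $ji$ is an anodyne cofibration \cite[Remark 2.19]{Hen20}.
\item\label{S2} Every combinatorial premodel category has a \emph{left saturation}. This is a left saturated combinatorial premodel structure with the same cofibrations and the same core fibrations. Its anodyne cofibrations are the acyclic cofibrations of the original structure \cite[Theorem 4.1]{Hen20}.
\end{enumerate}

The next statement is a variant of \cite[Proposition 5.3]{Hen20}, in which the class of equivalences is given in advance.

\begin{prop}\label{prop:recognition}
Let $\Mcal$ be a left saturated premodel category, and let $\Wcal$ be a class of maps which satisfies $2$-out-of-$3$ and is closed under retracts. Assume that $\Wcal$ contains the anodyne cofibrations and the anodyne fibrations, and that every core fibration in $\Wcal$ is anodyne. Then $\Mcal$ is a Quillen model category with weak equivalences $\Wcal$.
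\end{prop}

\begin{proof}
Let $i \colon U \to V$ be a cofibration in $\Wcal$. Choose an anodyne cofibration $V \to V'$ with $V'$ fibrant. Factor $U \to V'$ as an anodyne cofibration $U \to U'$ followed by a fibration $q \colon U' \to V'$. Then $q$ is a core fibration in $\Wcal$, so it is anodyne, and $V \to V'$ lifts to a map $r \colon V \to U'$ under $U$.

Consider a lifting problem of $i$ against a core fibration $X \to Y$. Extend $V \to Y$ to $V'$, solve the resulting lifting problem for $U \to U'$, and precompose the solution with $r$. This solves the original problem. Hence $i$ is acyclic, and it is anodyne by saturation.

Finally, factor a fibration in $\Wcal$ as a cofibration followed by an anodyne fibration. The cofibration is in $\Wcal$, so it is anodyne, and the retract argument shows that the given fibration is anodyne.
\end{proof}

\begin{construction}\label{constr:premodel}
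For a contractible theory $\Dcal$, we make $\Mod(\Dcal)$ into a combinatorial premodel category. The cofibrations are generated by the maps $F\partial D_k \to FD_k$, and the anodyne cofibrations by the source maps $FD_k \to FD_{k+1}$, for $k \geqslant 0$.
\end{construction}

\begin{lemma}\label{lem:fibrations}
Every object of $\Mod(\Dcal)$ is fibrant. A morphism is an anodyne fibration if and only if it is both a fibration and a weak equivalence.
\end{lemma}

\begin{proof}
As $FD_k$ is contractible, every $k$-cell $u$ of a model admits a $(k+1)$-cell $u \to u$. So all objects are fibrant, and anodyne fibrations are weak equivalences. Conversely, let $f$ be a fibration and a weak equivalence, and take $\sigma$, $w$, $w'$ as in Definition~\ref{def:we}. Lift the cell $f(w') \to w$ to a cell with source $w'$. Its target has boundary $\sigma$ and is sent to $w$.
\end{proof}

\section{The nerve of a model}
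\label{sec:nerve}

The goal of this section is to show that the homotopy groups of a model can be read on its category of elements. The theories considered here are contractible, but need not be cellular.

\begin{definition}
Let $X$ be a model of a globular theory $\Dcal$. Its \emph{nerve} $NX$ is the classifying space of the category $\Dcal/X$ of pairs $(A, f \colon FA \to X)$. Equivalently, $NX$ is the homotopy colimit of the presheaf $X$ over $\Dcal^{\op}$. Each $0$-cell of $X$ gives a point of $NX$.
\end{definition}

The functor $N$ sends filtered colimits to homotopy colimits. The main result of the section is:

\begin{theorem}\label{th:nerve}
Let $\Dcal$ be a contractible globular theory.
\begin{enumerate}
\item\label{th:nerve:paths} For a model $X$, the map $X_0 \to \pi_0 NX$ is surjective. For $x,y \in X_0$, the space of paths from $x$ to $y$ in $NX$ is naturally equivalent to the nerve of the model $X(x,y)$ of Construction~\ref{constr:hom}.
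\item\label{th:nerve:conn} A morphism $f$ is $m$-connected if and only if $Nf$ is. In particular, $N$ preserves and reflects weak equivalences.
\item\label{th:nerve:trunc} A model $X$ is an $n$-type if and only if $NX$ is $n$-truncated.
\end{enumerate}
\end{theorem}

The proof is an induction in which the theory changes at each step. For this reason it is essential to treat all contractible theories at once.

\begin{construction}\label{constr:hom}
Let $\Dcal'$ be the category whose objects are the globular sums, and whose morphisms $A \to A'$ are the morphisms $\Sigma A \to \Sigma A'$ of $\Dcal$ that preserve the two $0$-cells $0$ and $1$. For a $\Dcal$-model $X$ and $x,y \in X_0$, set
\[ X(x,y)(A) = \{ f \in X(\Sigma A) \mid f(0)=x,\ f(1)=y \}. \]
This is a model of $\Dcal'$. Its $k$-cells are the $(k+1)$-cells of $X$ with $0$-source $x$ and $0$-target $y$. If $X$ is contractible, then so is each $X(x,y)$.

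The presheaf on $\Dcal'$ represented by $A$ is $(F\Sigma A)(0,1)$. Hence $\Dcal'$ is a globular theory, and it is contractible when $\Dcal$ is. The nerve of $X(x,y)$ is always formed over $\Dcal'$.
\end{construction}

\begin{construction}
For a nonempty finite set $S$, let $N_S X$ be the classifying space of the category of triples
\[ (A,\ f \colon FA \to X,\ a \colon S \to (FA)_0), \]
whose morphisms are the morphisms of $\Dcal/X$ compatible with $a$. This is a contravariant functor of $S$, for arbitrary maps of finite sets. Taking $S = \{0,\dots,k\}$ gives a simplicial space $N_\bullet X$. It decomposes as
\[ N_k X = \coprod_{x_0,\dots,x_k \in X_0} X\langle x_0,\dots,x_k\rangle \]
according to the values $x_i = f(a_i)$. For $k \geqslant 1$ there is a natural map
\[ w \colon \prod_{i=1}^{k} N\bigl(X(x_{i-1},x_i)\bigr) \longrightarrow X\langle x_0,\dots,x_k\rangle. \]
It is induced by the functor which sends a family of maps $\Sigma A_i \to X$ to the glued map $\Sigma A_1 \vee \dots \vee \Sigma A_k \to X$, with the $k+1$ vertices of the wedge as marked $0$-cells.
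\end{construction}

\begin{lemma}\label{lem:marked}
Let $X$ be a model of a contractible theory $\Dcal$.
\begin{enumerate}
\item\label{lem:marked:zero} Each space $X\langle x\rangle$ is contractible.
\item\label{lem:marked:real} The realization of $N_\bullet X$ is naturally equivalent to $NX$.
\item\label{lem:marked:w} If every contractible model of $\Dcal'$ has an $m$-connected nerve, then the maps $w$ are $(m+1)$-connected.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{lem:marked:zero} The category defining $X\langle x\rangle$ has an initial object, namely $x \colon FD_0 \to X$ with the generating cell marked.

\ref{lem:marked:real} The space $N_k X$ is the homotopy colimit, over $(A,f) \in \Dcal/X$, of the sets $(FA)_0^{k+1}$. For a nonempty set $V$, the simplicial set $[k] \mapsto V^{k+1}$ is contractible. The claim follows by exchanging the two homotopy colimits.

\ref{lem:marked:w} Consider the comma category of the functor inducing $w$ over an object $(A,f,a)$. One of its objects consists of globular sums $A_1,\dots,A_k$ and of a map $\Sigma A_1 \vee \dots \vee \Sigma A_k \to FA$ sending the vertices to $a_0,\dots,a_k$; the maps to $X$ are then determined by $f$. So this comma category is
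\[ \prod_{i=1}^k \Dcal'/\bigl((FA)(a_{i-1},a_i)\bigr). \]
As $FA$ is contractible, the $\Dcal'$-models $(FA)(a_{i-1},a_i)$ are contractible. Hence the comma category is $m$-connected, which means that its map to the point is $(m+1)$-connected. As in Quillen's Theorem A, $w$ is the homotopy colimit of these maps over all $(A,f,a)$.
\end{proof}

\begin{prop}\label{prop:contractible}
A contractible model of a contractible theory has a contractible nerve.
\end{prop}

\begin{proof}
We show by induction on $m \geqslant -1$ that, for every contractible theory and every contractible model $X$, the space $NX$ is $m$-connected. The case $m=-1$ holds because $X$ has a $0$-cell.

Assume the statement for $m$, and apply it to the theory $\Dcal'$. The source of each map $w$ is then $m$-connected, and $w$ is $(m+1)$-connected by Lemma~\ref{lem:marked}. So each space $X\langle x_0,\dots,x_k\rangle$ is $m$-connected. It follows that the map of simplicial spaces
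\[ N_k X \longrightarrow X_0^{k+1} \]
is $(m+1)$-connected for $k \geqslant 1$. It is an equivalence for $k=0$.

A map of simplicial spaces which is $(r-k)$-connected in each degree $k$ has an $r$-connected realization \cite[Lemma 2.4]{ERW19}. We apply this with $r=m+2$. The realization of the target is contractible, and that of the source is $NX$. Hence $NX$ is $(m+1)$-connected.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:nerve}]
By Proposition~\ref{prop:contractible} and Lemma~\ref{lem:marked}, the maps $w$ are equivalences for every model $X$. The inclusions of the $\Sigma A_i$ in their wedge give a homotopy between the composite
\[ \prod_{i=1}^{k} N\bigl(X(x_{i-1},x_i)\bigr) \xrightarrow{\ w\ } X\langle x_0,\dots,x_k\rangle \longrightarrow \prod_{i=1}^k X\langle x_{i-1},x_i\rangle \]
and the product of the maps $w$ for single pairs. So the second map is an equivalence. Since $N_0X \simeq X_0$, this says that $N_\bullet X$ satisfies the Segal condition.

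Let $S = S' \cup S''$, where $S' \cap S''$ is a single element $s$. The construction $N_S X$ is functorial in all maps of finite sets, so we may reorder $S$ in such a way that $S'$ is an initial segment and $S''$ a final segment. The Segal condition then shows that $N_S X$ is the homotopy pullback of $N_{S'}X$ and $N_{S''}X$ over $N_{\{s\}}X$. In other words, $N_\bullet X$ is a groupoid object of $\Scal$.

Groupoid objects of $\Scal$ are effective \cite[Corollary 6.1.3.20]{Lur09}. Hence $N_1X$ is the homotopy pullback $N_0X \times_{NX} N_0X$, and $N_0X \to NX$ is surjective on $\pi_0$. Taking the fibre over $(x,y)$ gives \ref{th:nerve:paths}. In particular, $x$ and $y$ are in the same component of $NX$ if and only if there is a $1$-cell $x \to y$.

We prove \ref{th:nerve:conn} by induction on $m$, for all contractible theories. There is nothing to prove for $m=-1$. For $m \geqslant 0$, a morphism $f \colon X \to Y$ is $m$-connected if and only if it is $0$-connected and all the morphisms $X(x,y) \to Y(fx,fy)$ are $(m-1)$-connected. By \ref{th:nerve:paths} and the induction hypothesis, this means that $Nf$ is surjective on $\pi_0$ and $(m-1)$-connected on path spaces, that is, $m$-connected.

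For \ref{th:nerve:trunc}, first take $n=-2$. A model is contractible if and only if its map to the terminal model is a weak equivalence, so this case follows from \ref{th:nerve:conn} and Proposition~\ref{prop:contractible}. For $n \geqslant -1$, a model $X$ is an $n$-type if and only if all the $X(x,y)$ are $(n-1)$-types, and we conclude by induction using \ref{th:nerve:paths}.
\end{proof}

\begin{cor}\label{cor:test}
Every coherator $\Ccal$ is a strict test category.
\end{cor}

\begin{proof}
We use the criterion of \cite[\S 1.6]{Mal05}. It requires that finite products of representable presheaves, including the empty product, have contractible categories of elements. It also requires a presheaf with a contractible category of elements and two disjoint global points.

Finite products of representables are contractible models, so Proposition~\ref{prop:contractible} applies to them. Let $E$ be the globular set with two $0$-cells in which every pair of parallel cells bounds exactly one cell. Each generator of $\Ccal$ has a unique interpretation in $E$. So $E$ is a contractible model, and it contains two disjoint copies of the terminal model.
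\end{proof}

\section{Cell attachments}
\label{sec:cells}

We now turn to the behaviour of $N$ on cofibrations. In this section $\Ccal$ is a cellular theory, which need not be contractible. We fix a sequence $(\Ccal_\alpha)_{\alpha \leqslant \lambda}$ as in Definition~\ref{def:coherator}, with generators $\varphi_\alpha = (k_\alpha, A_\alpha, b_\alpha)$, and we write $F_\alpha$ for the free $\Ccal_\alpha$-model functor.

\begin{theorem}\label{th:cells}
There is an equivalence $NFL \simeq |L|$, natural in the globular set $L$. Moreover, for every inclusion of globular sets $K \subset L$ and every $\Ccal$-model $X$, the functor $N$ sends any pushout square
\[
\begin{tikzcd}
FK \ar[r] \ar[d] & X \ar[d] \\
FL \ar[r] & X^L
\end{tikzcd}
\]
to a homotopy pushout square.
\end{theorem}

The point of the theorem is that $X$ is arbitrary. We will replace $NX$ by a smaller complex $BX$, with a cell for each cell of $X$ and a cell for each instance of a generator. In a pushout, the new cells of these two kinds cancel in pairs.

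\begin{notation}
Given a $\Ccal_\beta$-model $X$, an inclusion $K \subset L$, a map $K \to X$ and an ordinal $\alpha \leqslant \beta$, we write $X^L_\alpha$ for the pushout $X \amalg_{F_\alpha K} F_\alpha L$ formed in $\Mod(\Ccal_\alpha)$. Forgetful functors are omitted from the notation.
\end{notation}

\begin{lemma}\label{lem:pushout}
For $\alpha \leqslant \beta$, the maps $X \to X^L_\alpha \to X^L_\beta$ are injective. Moreover:
\begin{enumerate}
\item If $\beta$ is a limit ordinal, $X^L_\beta$ is the union of the $X^L_\alpha$ for $\alpha<\beta$.
\item\label{lem:pushout:succ} If $\beta = \alpha+1$, then $X^L_\beta$ is the union of a sequence of $\Ccal_\alpha$-models
\[ X = Y_{-1} \subset Y_0 \subset Y_1 \subset \cdots \]
with $Y_0 = X^L_\alpha$. Here $Y_{r+1}$ is obtained from $Y_r$ by a pushout in $\Mod(\Ccal_\alpha)$ which attaches one cell $\varphi_\alpha(y)$, with boundary $y \circ b_\alpha$, for each
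\[ y \in S_r := Y_r(A_\alpha) \setminus Y_{r-1}(A_\alpha). \]
\end{enumerate}
\end{lemma}

\begin{proof}
We argue by induction on $\beta$, for all $X$ and all $K \subset L$. For $\beta=0$, monomorphisms of globular sets are stable under pushout.

If $\beta$ is a limit ordinal, filtered colimits of models are computed in globular sets. So the union of the $X^L_\alpha$ carries all the operations $\varphi_\alpha$ for $\alpha<\beta$, and it has the universal property of $X^L_\beta$.

Let $\beta=\alpha+1$, and define the $Y_r$ as in the statement. The induction hypothesis, applied to $K \subset L$ and to coproducts of copies of $\partial D_{k_\alpha} \subset D_{k_\alpha}$, shows that all the maps $Y_{r-1} \to Y_r$ are injective. Let $Y$ be their union. As $A_\alpha$ is finite, an element $y \in Y(A_\alpha)$ lies either in $X(A_\alpha)$ or in exactly one set $S_r$. We define $\varphi_\alpha(y)$ by the structure of $X$ in the first case, and as the attached cell in the second. This makes $Y$ a $\Ccal_\beta$-model containing $X$.

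Let $Z$ be a $\Ccal_\beta$-model, and let $Y_0 \to Z$ be a morphism of $\Ccal_\alpha$-models whose restriction to $X$ preserves $\varphi_\alpha$. It extends uniquely to a morphism $Y \to Z$ of $\Ccal_\beta$-models, since the image of each attached cell is forced. Hence $Y = X^L_\beta$.
\end{proof}

\begin{prop}\label{prop:B}
There are functors $B_\alpha \colon \Mod(\Ccal_\alpha) \to \Top$, for $\alpha \leqslant \lambda$, with the following properties.
\begin{enumerate}
\item\label{prop:B:cells} $B_0X = |X|$. The space $B_{\alpha+1}X$ is obtained from $B_\alpha X$ by attaching, naturally in $X$, one cell $h_x$ of dimension $k_\alpha+1$ for each $x \in X(A_\alpha)$. At a limit stage, $B_\beta X$ is the union of the previous ones.
\item\label{prop:B:push} For every $\Ccal_\alpha$-model $X$, every inclusion $K \subset L$ and every map $K \to X$, the natural map
\[ B_\alpha X \cup_{|K|} |L| \longrightarrow B_\alpha(X^L_\alpha) \]
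is a weak homotopy equivalence.
\end{enumerate}
\end{prop}

\begin{proof}
By \ref{prop:B:cells}, $B_\alpha X$ will be a cell complex whose cells are indexed by sets of the form $X(A)$. So $B_\alpha$ will preserve filtered colimits and send injective morphisms to inclusions of subcomplexes. We construct $B_\alpha$ and prove \ref{prop:B:push} by a simultaneous induction.

For $\alpha=0$, the map in \ref{prop:B:push} is a homeomorphism. At a limit ordinal $\beta$, Lemma~\ref{lem:pushout} shows that $B_\beta(X^L_\beta)$ is the union of the subcomplexes $B_\alpha(X^L_\alpha)$. So the map in \ref{prop:B:push} is the union of a chain of weak equivalences between subcomplexes, and is a weak equivalence.

For the successor step, write $(k,A,b)$ for $\varphi_\alpha$. Property \ref{prop:B:push} with $X=K=\emptyset$ shows that $B_\alpha F_\alpha A$ is weakly equivalent to $|A|$, and hence weakly contractible. We can therefore choose an extension
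\[ c \colon |D_k| \longrightarrow B_\alpha F_\alpha A \]
of the map $|\partial D_k| \to |F_\alpha A| \subset B_\alpha F_\alpha A$ defined by $b$.

Let $X$ be a $\Ccal_{\alpha+1}$-model, and view $x \in X(A)$ as a morphism $F_\alpha A \to X$. We have two maps $|D_k| \to B_\alpha X$. One is the cell $\varphi_\alpha(x)$ of $|X|$, and the other is $B_\alpha(x) \circ c$. Both restrict to $x \circ b$ on the boundary, so together they define a map $|\partial D_{k+1}| \to B_\alpha X$. We attach $h_x$ along this map. This defines $B_{\alpha+1}$.

To prove \ref{prop:B:push} for $\alpha+1$, let $Y_r$ and $S_r$ be as in Lemma~\ref{lem:pushout}. The complex $B_{\alpha+1}(X^L_{\alpha+1})$ is the union, for $r \geqslant 0$, of the subcomplexes
\[ Z_r = B_\alpha Y_r \ \cup \bigcup_{y \in Y_{r-1}(A)} h_y. \]
The map $B_{\alpha+1}X \cup_{|K|} |L| \to Z_0$ is obtained from the weak equivalence $B_\alpha X \cup_{|K|} |L| \to B_\alpha Y_0$ by attaching the same cells $h_x$, for $x \in X(A)$, to both sides. So it is a weak equivalence.

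It remains to see that each inclusion $Z_r \subset Z_{r+1}$ is a weak equivalence. It factors as
\[ Z_r \longrightarrow Z_r \cup \bigcup_{y \in S_r} \bigl( \varphi_\alpha(y) \cup h_y \bigr) \longrightarrow Z_{r+1}. \]
For $y \in S_r$, one hemisphere of the boundary of $h_y$ is the new cell $\varphi_\alpha(y)$. The other is $B_\alpha(y) \circ c$, which lies in $B_\alpha Y_r \subset Z_r$. So the first map is a pushout of a coproduct of hemisphere inclusions $|D_k| \to |D_{k+1}|$, and it is a weak equivalence. The second map is obtained from
\[ B_\alpha Y_r \cup \bigcup_{y \in S_r} \varphi_\alpha(y) \longrightarrow B_\alpha Y_{r+1} \]
by attaching the cells $h_y$, for $y \in Y_r(A)$, to both sides. This last map is a weak equivalence by \ref{prop:B:push} for $\alpha$, applied to the pushout defining $Y_{r+1}$.
\end{proof}

\begin{lemma}\label{lem:BN}
The functor $B = B_\lambda$ is naturally weakly equivalent to $N$.
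\end{lemma}

\begin{proof}
For a functor $\Phi \colon \Mod(\Ccal) \to \Top$, consider the natural map
\begin{equation}\label{eq:assembly}
\hocolim_{(A,f) \in \Ccal/X} \Phi(FA) \longrightarrow \Phi(X).
\end{equation}
Suppose first that $\Phi(X) = X(A')$, as a discrete space. The source of \eqref{eq:assembly} is the classifying space of the category of diagrams $FA' \to FA \to X$. This category is a disjoint union, indexed by $X(A')$, of categories with an initial object. So \eqref{eq:assembly} is a weak equivalence.

The functors for which \eqref{eq:assembly} is a weak equivalence are stable under products with a fixed space, homotopy pushouts and homotopy colimits of chains. The functor $B$ is built from the empty functor by attaching cells of the form $|D_d| \times X(A')$, so \eqref{eq:assembly} is a weak equivalence for $\Phi=B$. Finally, each $BFA$ is weakly contractible by Proposition~\ref{prop:B}. Hence the source of \eqref{eq:assembly} maps by a weak equivalence to the homotopy colimit of the point, which is $NX$.
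\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cells}]
By Lemma~\ref{lem:BN} we may replace $N$ by $B$. Proposition~\ref{prop:B} with $X=K=\emptyset$ gives natural weak equivalences $|L| \to BFL$. The general case of the same proposition then says that $B$ sends the square to a homotopy pushout.
\end{proof}

\section{The model structure on $\infty$-groupoids}
\label{sec:model}

From now on $\Ccal$ is a coherator, so that both of the previous sections apply to it.

\begin{construction}\label{constr:Pi}
For a space $Y$, consider the globular set whose $k$-cells are the maps $|D_k| \to Y$. Its $A$-shaped diagrams are the maps $|A| \to Y$. By the Yoneda lemma, a natural interpretation of a generator $(k,A,b)$ is a filler for a certain sphere in $|A|$, and such a filler exists because $|A|$ is contractible. Choosing these fillers inductively gives a \emph{fundamental $\infty$-groupoid functor}
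\[ \Pi \colon \Top \to \Mod(\Ccal). \]
It has a left adjoint $X \mapsto \|X\|$, and $\|FG\| = |G|$ for every globular set $G$. It is immediate from Definition~\ref{def:we} that $\Pi$ sends weak homotopy equivalences to weak equivalences.
\end{construction}

\begin{theorem}\label{th:main}
Let $\Ccal$ be any coherator.
\begin{enumerate}
\item\label{th:main:model} The premodel structure of Construction~\ref{constr:premodel}, with the weak equivalences of Definition~\ref{def:we}, is a proper combinatorial Quillen model structure on $\Mod(\Ccal)$ in which every object is fibrant.
\item\label{th:main:equiv} For every choice of $\Pi$, the adjunction $\|-\| \colon \Mod(\Ccal) \rightleftarrows \Top \colon \Pi$ is a Quillen equivalence. The left derived functor of $\|-\|$ is $N$.
\end{enumerate}
\end{theorem}

For the second part we need two lemmas. They concern the natural transformation $\gamma \colon NX \to \|X\|$, of functors with values in $\Scal$, given by
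\[ NX \xleftarrow{\ \sim\ } \hocolim_{(A,f) \in \Ccal/X} \|FA\| \longrightarrow \|X\|. \]

\begin{lemma}\label{lem:gamma}
If $X$ is cofibrant, then $\gamma \colon NX \to \|X\|$ is an equivalence.
\end{lemma}

\begin{proof}
Both functors preserve the initial object. Both send pushouts of the maps $F\partial D_k \to FD_k$ to homotopy pushouts, and transfinite composites of such pushouts to homotopy colimits; for $N$ we use Theorem~\ref{th:cells}. The map $\gamma$ is an equivalence on $FD_k$, where both sides are contractible. As $\partial D_{k+1} = D_k \amalg_{\partial D_k} D_k$, it is an equivalence on each $F\partial D_k$ by induction. It is therefore an equivalence on all cell complexes and on their retracts.
\end{proof}

\begin{lemma}\label{lem:counit}
For every space $Y$, the composite $\varepsilon \colon N\Pi Y \to \|\Pi Y\| \to Y$ of $\gamma$ with the counit is an equivalence.
\end{lemma}

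\begin{proof}
By Theorem~\ref{th:nerve}, all the structure maps of the simplicial space $[m] \mapsto N\Pi(Y^{\Delta^m})$ are equivalences. So there are natural equivalences
\[ N\Pi Y \ \simeq\ \hocolim_{[m] \in \Delta^{\op}}\ \hocolim_{A \in \Ccal^{\op}}\ \Top(|A| \times \Delta^m, Y) \ \simeq\ \hocolim_{A \in \Ccal^{\op}}\ \Map(|A|,Y). \]
The inclusions of the constant maps $Y \to \Map(|A|,Y)$ are equivalences, natural in $A$. The category $\Ccal$ is contractible, by Proposition~\ref{prop:contractible} applied to the terminal model. Hence there is a natural equivalence $Y \simeq N\Pi Y$.

Its composite with $\varepsilon$ is a natural endomorphism of the localization functor $\Top \to \Scal$, and so of the identity functor of $\Scal$. That functor is corepresented by the point, so by the Yoneda lemma all its endomorphisms are homotopic to the identity. Thus $\varepsilon$ is an equivalence.
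\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
\ref{th:main:model} By Theorem~\ref{th:nerve}, the class $\Wcal$ of weak equivalences consists of the maps inverted by $N$. So it satisfies $2$-out-of-$3$ and is closed under retracts and filtered colimits.

Let $X$ be any $\infty$-groupoid. By Theorem~\ref{th:cells}, $N$ sends the map $X \to X \amalg_{FD_k} FD_{k+1}$ to a homotopy pushout of the equivalence $|D_k| \to |D_{k+1}|$. So this map is in $\Wcal$, and it follows that all anodyne cofibrations are in $\Wcal$. The other hypotheses of Proposition~\ref{prop:recognition} are given by Lemma~\ref{lem:fibrations}. We obtain a Quillen model structure.

It is right proper because every object is fibrant. By Theorem~\ref{th:cells}, weak equivalences are stable under pushout along a single cell attachment. Passing to transfinite composites and retracts gives left properness.

\ref{th:main:equiv} The functor $\|-\|$ sends the generating cofibrations to the boundary inclusions of discs, and the generating anodyne cofibrations to hemisphere inclusions. So it is a left Quillen functor. Its derived functor is $N$ by Lemma~\ref{lem:gamma}.

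By Lemma~\ref{lem:counit}, $\Pi$ reflects weak equivalences. All spaces are fibrant, so it remains to check that the unit $u \colon X \to \Pi\|X\|$ is a weak equivalence for cofibrant $X$. By naturality of $\gamma$ and a triangle identity, the composite
\[ NX \xrightarrow{\ Nu\ } N\Pi\|X\| \xrightarrow{\ \varepsilon\ } \|X\| \]
is $\gamma$. The two lemmas show that $Nu$ is an equivalence, and so $u \in \Wcal$.
\end{proof}

\begin{cor}
Every morphism of coherators induces a Quillen equivalence between the categories of $\infty$-groupoids.
\end{cor}

\begin{proof}
The restriction functor is right Quillen, as it preserves underlying globular sets. It carries a fundamental $\infty$-groupoid functor to another one. We conclude by $2$-out-of-$3$ for Quillen equivalences.
\end{proof}

\section{The model structure on $n$-groupoids}
\label{sec:truncated}

The definition of $n$-groupoids involves equations between $n$-cells, so Section~\ref{sec:cells} does not apply to them directly. We will instead see them as particular $\infty$-groupoids. They are not cofibrant as such, and we will use that Theorem~\ref{th:cells} needs no cofibrancy. We fix an integer $n \geqslant 0$.

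\begin{definition}\label{def:ngpd}
An \emph{$n$-coherator} is a bounded cellular theory whose generators have dimension at most $n$, and in which every sphere $\partial D_k \to FA$ with $\dim A \leqslant k \leqslant n$ bounds a cell.

An \emph{$n$-groupoid} is a model $X$ of this theory which has no cells of dimension greater than $n$ and satisfies the following equations: if $u$ and $v$ are parallel $n$-cells of $FA$ with $\dim A \leqslant n$, then $x(u) = x(v)$ for all $x \colon FA \to X$. We write $\Gpd_n$ for the category of $n$-groupoids.
\end{definition}

It is more usual, as in \cite{HL23}, to impose the equations while the theory is being built. This gives the same notion: in a bounded theory the boundaries of the generators do not involve the $n$-cells of their arities (Lemma~\ref{lem:bounded}), so the equations can be postponed to the end.

Let $\Top_n$ be the left Bousfield localization of $\Top$ at $|\partial D_{n+2}| \to |D_{n+2}|$. Its weak equivalences are the \emph{$n$-equivalences}, that is, the maps inducing isomorphisms on $\pi_k$ for $k \leqslant n$ at all base points.

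\begin{theorem}\label{th:truncated}
For every $n$-coherator, $\Gpd_n$ has a proper combinatorial Quillen model structure in which every object is fibrant. Its weak equivalences and fibrations are those of $\infty$-groupoids, through the embedding of Lemma~\ref{lem:tau}. There are left Quillen equivalences
\[ \Gpd_n \longleftarrow \Mcal_n \longrightarrow \Top_n, \]
where $\Mcal_n$ is a left Bousfield localization of a category of $\infty$-groupoids. The fundamental $n$-groupoid functor induces an equivalence between the homotopy theories of $n$-truncated spaces and of $n$-groupoids.
\end{theorem}

\begin{construction}
We extend the given $n$-coherator as follows. For $k = n+1, n+2, \dots$ in turn, add one generator for each sphere $\partial D_k \to FA$ with $\dim A \leqslant k$. By Lemma~\ref{lem:bounded}, generators of dimension $k$ do not change the cells of dimension less than $k$ in the free models. So in the resulting theory $\Ccal$, every sphere $\partial D_k \to FA$ with $\dim A \leqslant k$ bounds a cell. By Corollary~\ref{cor:bounded}, $\Ccal$ is a coherator.
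\end{construction}

\begin{lemma}\label{lem:tau}
The category $\Gpd_n$ is equivalent to the full subcategory of those $X \in \Mod(\Ccal)$ whose source and target maps $X_{k+1} \to X_k$ are equal and bijective for all $k \geqslant n$. This subcategory is closed under filtered colimits and consists of $n$-types. It has a reflector $\tau$, and the unit $X \to \tau X$ is $(n+1)$-connected.
\end{lemma}

\begin{proof}
An object of the subcategory is clearly an $n$-type. It satisfies the equations of Definition~\ref{def:ngpd} because $\Ccal$ is contractible. Closure under filtered colimits is also clear.

Conversely, extend an $n$-groupoid $X$ to a globular set by putting $X_k = X_n$ for $k>n$. A generator $(k,A,b)$ with $k>n$ has at most one interpretation in $X$. It has one if and only if, for each $x \in X(A)$, the two cells forming $x \circ b$ are equal. This is automatic for $k>n+1$.

For $k=n+1$, Lemma~\ref{lem:bounded} shows that $b$ comes from the free model, for the $n$-coherator, on the $n$-skeleton $\sk_n A$. Let $\bar A$ be the quotient of $\sk_n A$ which identifies the source and the target of each $(n+1)$-cell of $A$. It is a globular sum of dimension at most $n$, and the restriction of $x$ to $\sk_n A$ factors through it. So the two cells are equal, by the equations of $X$. This gives the claimed equivalence.

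Now let $X$ be any $\Ccal$-model. Write $u \sim v$ if there is an $(n+1)$-cell $u \to v$; by contractibility, this is an equivalence relation on $n$-cells. Let $\tau X$ have the same cells as $X$ in dimensions less than $n$, and the set $X_n/{\sim}$ in dimension $n$.

We check that each generator $\varphi=(n,A,b)$ respects $\sim$. Let $x,x' \in X(A)$ agree in dimensions less than $n$ and take related values on each $n$-cell. Let $A^+$ be the globular sum obtained from $A$ by replacing each $n$-cell with an $(n+1)$-disc. Then $x$ and $x'$ are the restrictions of a map $A^+ \to X$ along the two inclusions $A \rightrightarrows A^+$. By Lemma~\ref{lem:bounded}, the sphere $b$ comes from $F(\sk_{n-1}A)$, on which these inclusions agree. So the two images of $\varphi$ in $FA^+$ are parallel, and they bound a cell. Hence $\varphi(x) \sim \varphi(x')$.

Thus $\tau X$ is a model of the $n$-coherator. It satisfies the equations, because diagrams in $\tau X$ lift to $X$ and $\Ccal$ is contractible. The map $X \to \tau X$ is then a morphism of $\Ccal$-models, and is visibly universal. It is $(n+1)$-connected directly from Definition~\ref{def:we}.
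\end{proof}

Let $\Wcal_n$ be the class of morphisms $f$ of $\Mod(\Ccal)$ such that $Nf$ is an $n$-equivalence. It satisfies $2$-out-of-$3$ and is closed under retracts and filtered colimits. By Theorem~\ref{th:nerve} and Lemma~\ref{lem:tau}, a morphism between $n$-types is in $\Wcal_n$ if and only if it is a weak equivalence, and every unit $X \to \tau X$ is in $\Wcal_n$. Consequently:
\begin{equation}\label{eq:tau}
f \in \Wcal_n \quad \Longleftrightarrow \quad \tau f \text{ is a weak equivalence.}
\end{equation}

\begin{construction}
Enlarge the anodyne cofibrations of $\Mod(\Ccal)$ by adding the generators $F\partial D_k \to FD_k$ for all $k \geqslant n+2$. Let $\Mcal_n$ be the left saturation \ref{S2} of the resulting premodel category. Each added map is the homotopy codiagonal of the previous one, so this is the saturated left Bousfield localization of \cite[Theorem 7.3 and Remark 7.4]{Hen20} at the first of them. The fibrant objects of $\Mcal_n$ are the $n$-types.
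\end{construction}

\begin{lemma}\label{lem:Mn}
$\Mcal_n$ is a Quillen model category with weak equivalences $\Wcal_n$.
\end{lemma}

\begin{proof}
Attaching a cell of dimension at least $n+2$ to a space is an $n$-equivalence. So, by Theorem~\ref{th:cells}, the anodyne cofibrations before saturation are in $\Wcal_n$. By \ref{S1} and $2$-out-of-$3$, so are those of $\Mcal_n$. The anodyne fibrations have not changed. A core fibration of $\Mcal_n$ is a fibration of $\Mod(\Ccal)$ between $n$-types. If it is in $\Wcal_n$, then it is a weak equivalence, and so it is anodyne by Lemma~\ref{lem:fibrations}. We conclude by Proposition~\ref{prop:recognition}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:truncated}]
The category $\Gpd_n$ is locally presentable. We make it a premodel category using the images under $\tau$ of the generators of Construction~\ref{constr:premodel}. Its fibrations and anodyne fibrations are then those of $\Mod(\Ccal)$, and all its objects are fibrant.

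A pushout in $\Gpd_n$ is computed by applying $\tau$ to the pushout in $\Mod(\Ccal)$. So the pushouts of the generating anodyne cofibrations are the maps
\[ X = \tau X \longrightarrow \tau\bigl(X \amalg_{FD_k} FD_{k+1}\bigr). \]
They are weak equivalences, by Theorem~\ref{th:main} and \eqref{eq:tau}. Weak equivalences are closed under filtered colimits, so Proposition~\ref{prop:recognition} and Lemma~\ref{lem:fibrations} give the model structure. It is right proper since every object is fibrant. Left properness follows from that of $\Mod(\Ccal)$, again by \eqref{eq:tau}.

The functor $\tau \colon \Mcal_n \to \Gpd_n$ preserves cofibrations and weak equivalences, so it is left Quillen. Its right adjoint reflects weak equivalences, and its unit is in $\Wcal_n$. Hence it is a Quillen equivalence.

The functor $\|-\| \colon \Mcal_n \to \Top_n$ preserves cofibrations. It sends the anodyne cofibrations before saturation to $n$-equivalences, and hence by \ref{S1} it does so for all anodyne cofibrations of $\Mcal_n$. So it is left Quillen. By Theorem~\ref{th:main}, $N$ is an equivalence from the homotopy theory of $\Mod(\Ccal)$ to $\Scal$, and by definition it matches $\Wcal_n$ with the $n$-equivalences. It therefore remains an equivalence after localizing both sides, which shows that $\|-\| \colon \Mcal_n \to \Top_n$ is a Quillen equivalence.

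The resulting equivalence sends an $n$-truncated space $Y$ to $\tau \Pi Y$, which is its fundamental $n$-groupoid.
\end{proof}

\appendix

\section{Bounded theories}
\label{sec:bounded}

This appendix records that, in a bounded theory, cells of low dimension do not depend on cells of high dimension. The statements are standard. We include proofs because they follow quickly from Lemma~\ref{lem:pushout}, whose notation we keep.

\begin{lemma}\label{lem:bounded}
Let $\Ccal$ be a bounded cellular theory.
\begin{enumerate}
\item\label{lem:bounded:1} If $K \subset L$ is bijective in dimensions at most $j$, then so is $X \to X^L_\alpha$. In particular, so is $F_\alpha K \to F_\alpha L$.
\item\label{lem:bounded:2} For any $K \subset L$, the map $X^L_\alpha \to X^L_{\alpha+1}$ is bijective in dimensions less than $k_\alpha$. In particular, so is $F_\alpha L \to F_{\alpha+1} L$.
\end{enumerate}
\end{lemma}

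\begin{proof}
We prove \ref{lem:bounded:1} by induction on $\alpha$. The initial and limit cases are clear. For the successor step, use the sequence $(Y_r)$ of Lemma~\ref{lem:pushout}. By induction, $X \to Y_0$ is bijective in dimensions at most $j$. If $k_\alpha \leqslant j$, then $\dim A_\alpha \leqslant j$, so $Y_0(A_\alpha) = X(A_\alpha)$ and no cell is ever attached. If $k_\alpha > j$, the induction hypothesis applies to each map $Y_r \to Y_{r+1}$.

Point \ref{lem:bounded:2} follows by applying \ref{lem:bounded:1}, with $j = k_\alpha - 1$, to the maps $Y_r \to Y_{r+1}$ for $r \geqslant 0$.
\end{proof}

\begin{cor}\label{cor:bounded}
Let $\Ccal$ be a bounded cellular theory in which every sphere $\partial D_k \to FA$ with $\dim A \leqslant k$ bounds a cell. Then $\Ccal$ is contractible.
\end{cor}

\begin{proof}
Consider any sphere $\partial D_k \to FA$. Let $A' \subset A$ be the $k$-dimensional source of the pasting diagram $A$. It is a globular sum of dimension at most $k$ which contains all the cells of $A$ of dimension less than $k$. By Lemma~\ref{lem:bounded}, the sphere comes from $FA'$, where it bounds a cell.
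\end{proof}

\end{document}
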